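\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\ddc}{dd^c}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\semi}{\mathrm{sf}}
\newcommand{\OV}{\mathrm{OV}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Collapsing elliptic Calabi-Yau manifolds]{A Structure Theorem For Collapsing Elliptic Calabi-Yau Manifolds}
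\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Ricci-flat metrics on a generic Weierstrass Calabi-Yau manifold of any dimension as its elliptic fibers shrink. The description holds at every point, including the cusps of the discriminant, where two singular fibers collide. Up to a power of the fiber area $t$, the metric is locally either semi-flat or the product of a flat space with one member of a family of ALG gravitational instantons. This extends the Gross-Wilson picture of elliptic K3 surfaces to higher dimensions. We classify all non-collapsed blow-up limits and show that the maximal curvature is asymptotic to $8\sqrt6\,\pi\, t^{-1}\log(1/t)$.
\end{abstract}
\maketitle

\section{Introduction and background}

The aim of this paper is to determine the collapsing Calabi-Yau metric of a compact elliptic fibration near all of its singular fibers, and in particular where they collide.

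When the fibers of a Calabi-Yau fibration shrink, the Ricci-flat metrics converge away from the singular fibers to a metric on the base \cite{T2,GTZ1,HT}, and the Gromov-Hausdorff limit is homeomorphic to the base \cite{STZ,Sz}. Near the singular fibers, precise descriptions are available over a curve. Gross and Wilson \cite{GW} treated elliptic K3 surfaces with nodal fibers, Chen, Viaclovsky and Zhang \cite{CVZ} allowed all Kodaira fibers, and Li \cite{Li1} treated Lefschetz K3 fibrations. Yan \cite{Yan} asked what happens when singular fibers collide as they shrink. He separated three regimes, according to which of the two processes is faster, and proved a gluing theorem for non-compact models in the regime of slow collision.

Over a base of higher dimension the discriminant is typically singular, so collisions cannot be avoided. For elliptic fibrations over such a base, the closest result known to us concerns the limit metric: Gross, Tosatti and Zhang \cite{GTZ2} estimate it, up to logarithmic factors, along the normal crossing part of the discriminant. We describe the Ricci-flat metrics themselves, and all three regimes appear on one compact manifold.

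Let $B$ be a projective manifold of dimension $m\geq2$. Given sections $f_4$ of $-4K_B$ and $f_6$ of $-6K_B$, let
\[
\Pi:X\to B,\qquad X:\ y^2=x^3+f_4x+f_6,
\]
be the Weierstrass fibration, with zero section $\sigma$. Put
\[
\DD=4f_4^3+27f_6^2,\qquad D=\{\DD=0\},\qquad Z=\{f_4=f_6=0\}.
\]
We assume throughout that the fibration is \textbf{generic}: $D\neq\emptyset$, $d\DD\neq0$ along $D\setminus Z$, and $df_4\wedge df_6\neq0$ along $Z$. The transversality conditions hold for general $f_4,f_6$ when the two linear systems are base point free. Then $X$ is smooth, $K_X$ is trivial, and $D$ has a transversal cusp along $Z$.

Fix a K\"ahler form $\omega_B$ on $B$. For small $t>0$ let $\omega_t$ be the Ricci-flat K\"ahler metric in the class $\Pi^*[\omega_B]+t[\sigma]$. Its fibers have area $t$. Let $\omega_0$ be the limit metric on $B$, and $\rho$ the $\omega_0$-distance to $D$. Our first result describes $\omega_0$ at a collision.

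\begin{theorem}\label{thm:base}
Let $p\in Z$, and take coordinates $(s,b)\in\C^{m-1}\times\C$ centered at $p$ with $s_1=f_4$ and $b=f_6$. Near $p$ the metric $\omega_0$ is uniformly equivalent to $\ddc(|s|^2+\phi(s_1,b))$, where $\phi$ is the period function \eqref{eq:phi}. There are a positive Hermitian form $H$ and constants $\kappa,\alpha>0$ such that, on each small polydisc $\{|s|<r,\ |b|<r^{6/5}\}$, it has a potential
\[
H(s)+\kappa|b|^{5/3}+O(r^{2+\alpha}).
\]
\end{theorem}

\begin{remark}
The blow-up of $\omega_0$ at a cusp is therefore the product of $\C^{m-1}$ with a flat cone of angle $5\pi/3$. Its dilations do not preserve $D$. De Borbon \cite{dB} proposed the same behavior for conical metrics with large cone angle along a cuspidal curve.
\end{remark}

Two kinds of models enter the description of $\omega_t$. The first is the semi-flat metric $\omega_t^{\semi}=\omega_0+t\omega_F$ of \cite{GSVY}, where $\omega_F$ is flat of area one on the fibers. The second is the family of elliptic surfaces
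\[
M_a=\{y^2=x^3+ax+b\}\longrightarrow\C_b,\qquad a\in\C .
\]
Each $M_a$ carries a canonical complete Ricci-flat metric $\eta_a$ with fibers of area one (Proposition \ref{prop:ALG}), of the ALG type constructed by Hein \cite{H2}. It has two nodal fibers if $a\neq0$ and one cuspidal fiber if $a=0$. Our main result is:

\begin{theorem}\label{thm:main}
There are $\epsilon,\gamma>0$ such that the following hold for all small $t$ and all $j\geq0$.
\begin{enumerate}
\item On $\{\rho\geq t^{1/2-\epsilon}\}$, with norms taken in $\omega_t^{\semi}$,
\[
|\nabla^j(\omega_t-\omega_t^{\semi})|\leq C_j\,t\log(1/t)\,\rho^{-j-2}.
\]
\item For every $p\in D$ there are $a\in\C$ and an open embedding $\Psi$ of $\Pi^{-1}B(p,2t^{1/2-\epsilon})$ into $\C^{m-1}\times M_a$ such that, with norms taken in $t^{-1}\omega_t$,
\[
\big|\nabla^j\big(t^{-1}\omega_t-\Psi^*(\omega_{\Euc}+\eta_a)\big)\big|+|\nabla^j(J-\Psi^*J)|\leq C_jt^\gamma .
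\]
Either $|a|\asymp t^{-2/5}|f_4(p)|$ and $\Psi$ is holomorphic, or $a=0$ and $t^{-2/5}|f_4(p)|\leq t^{1/20}$.
\end{enumerate}
\end{theorem}

\begin{example}
For $B=\mathbb P^2$, the threefold $X$ is the resolved hypersurface of degree $18$ in $\mathbb P(1,1,1,6,9)$, and $D$ is a curve of degree $36$ with $216$ cusps. Near a cusp the two branches of $D$ are at distance about $|f_4|^{5/4}$, while the fibers have size $t^{1/2}$. Colliding is thus faster than, comparable to, or slower than collapsing when $|f_4(p)|\ll t^{2/5}$, $|f_4(p)|\asymp t^{2/5}$ or $|f_4(p)|\gg t^{2/5}$. The respective models are $M_0$, a surface $M_a$ with $a\neq0$, and the Ooguri-Vafa space \cite{OV}.
\end{example}

\begin{theorem}\label{thm:bubble}
Let $t_i\to0$, $x_i\in X$ and $r_i>0$ satisfy $\Vol B(x_i,r_i)\geq c\,r_i^{2m+2}$ in the metrics $\omega_{t_i}$. Then a subsequence of $(X,r_i^{-2}\omega_{t_i},x_i)$ converges smoothly. The limit is flat, or it is homothetic to
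\[
\C^{m-1}\times\text{\rm Taub-NUT}\qquad\text{or}\qquad\C^{m-1}\times M_a .
\]
The Taub-NUT limit always occurs, and every $M_a$ occurs if $Z\neq\emptyset$. Moreover, with $|\Rm|^2=R_{ijkl}R^{ijkl}$,
\[
\max_X|\Rm(\omega_t)|=\big(8\sqrt6\,\pi+o(1)\big)\frac{\log(1/t)}{t}.
\]
\end{theorem}

\begin{remark}
We do not treat reducible fibers, and our exponents are not optimal. Families of Taub-NUT metrics along a discriminant also appear in Li's non-compact models for SYZ fibrations \cite{Li2}.
\end{remark}

\subsection*{Guide to the proof}
We estimate the true metric directly, so that no global linear theory is needed.
\begin{enumerate}
\item Section \ref{S2} constructs $\eta_a$, with estimates that are uniform as $a\to\infty$.
\item Section \ref{S3} studies $\omega_0$. The two-sided bound comes from the Bochner formula for two holomorphic vector fields, patched with a barrier of the kind used in \cite{GP}. The expansion comes from an iteration on potentials in the spirit of \cite{CS}. We then show that the potentials of $\omega_t$ and $\omega_t^{\semi}$ differ by at most $t$ times a logarithm.
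\item This error is still too large at the scale of a bubble. In Section \ref{S4} we gain a power of $t$, using that the difference of two Calabi-Yau potentials is superharmonic for one metric and subharmonic for the other.
\item Section \ref{S5} identifies the bubble tree.
\end{enumerate}

\subsection*{Notation}
We write $\ddc=i\p\bar\p$ and $\Delta=g^{j\bar k}\p_j\p_{\bar k}$, and we omit pull-backs from the base. The relation $\asymp$ means equality up to uniform positive factors. Constants do not depend on $t$, on $a$, on the base point or on the scale, unless this is stated. The exponent $\gamma>0$ may decrease from line to line.

\section{Construction and properties of the model metrics}\label{S2}

\subsection{The Weierstrass family}
For the cubic $E_{a,b}:y^2=x^3+ax+b$ put
\[
\DD=4a^3+27b^2,\quad \nu=(|a|^3+|b|^2)^{1/12},\quad \ell=\log(2+|a|+|b|)+\log^+\frac1{|\DD|}.
\]
Let $I_1,I_2$ be the periods of $y\,dx$ over a positively oriented homology basis, and set
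\begin{equation}\label{eq:phi}
\phi=4\im(\bar I_1I_2),\qquad A=\phi_{b\bar b}=\frac i2\int_{E_{a,b}}\frac{dx}{y}\wedge\frac{d\bar x}{\bar y}.
\end{equation}
These do not depend on the basis. (The function $\phi$ is the special K\"ahler potential of the Argyres-Douglas theory \cite{AD}.) The scaling
\begin{equation}\label{eq:scale}
(x,y,a,b)\mapsto(\lambda^2x,\lambda^3y,\lambda^4a,\lambda^6b)
\end{equation}
multiplies $\phi$ by $|\lambda|^{10}$ and $A$ by $|\lambda|^{-2}$. Near a nodal cubic, the period $I_1$ of the vanishing cycle is a local equation of $\{\DD=0\}$, and $I_2-\frac1{2\pi i}I_1\log I_1$ is holomorphic. So $\phi$ is $C^1$ away from the origin, and homogeneity gives
\begin{equation}\label{eq:periods}
\begin{gathered}
|\phi|\leq C\nu^{10},\qquad|\phi_a|\leq C\nu^6,\qquad|\phi_b|\leq C\nu^4,\\
A\asymp\nu^{-2}\im\tau\asymp\nu^{-2}\log(100\,\nu^{12}/|\DD|).
\end{gathered}
\end{equation}
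Here $\tau$ is the modulus in the standard fundamental domain.

On a smooth family $\C/(\Z+\tau\Z)$ with fiber coordinate $z$, let
\[
\omega_F=\ddc\frac{(\im z)^2}{\im\tau}.
\]
This form is semipositive, has $\omega_F^2=0$, and is constant in real period coordinates. It is the Chern form of the N\'eron metric on $\mathcal O(\sigma)$, which depends only on the elliptic curve. Let $\chi$ be the Chern form of the smooth metric on $\mathcal O(\sigma)$ induced by the Fubini-Study metric of the plane. The logarithm of the ratio of the two metrics gives a function $\psi$ with
\begin{equation}\label{eq:neron}
\omega_F=\chi+\ddc\psi,\qquad|\psi|\leq C\ell .
\end{equation}
The bound follows from Tate's series for the N\'eron function \cite[VI.1]{Si}, since the numerator and denominator of the duplication formula have resultant a constant multiple of $\DD^2$.

Write $\underline u$ for the fiber average of $u$ with respect to $\omega_F$. If $\omega_F+\ddc u\geq0$ on a fiber, the Green function of the flat torus gives
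\begin{equation}\label{eq:fiber}
u\leq\underline u+C\im\tau .
\end{equation}
It also gives $\int e^{-c(u-\underline u)}\omega_F\leq C$ when $\im\tau$ is bounded. For a K\"ahler form $\omega$ on the base, the fiber average of $\Delta_{\omega+t\omega_F}u$ is $\Delta_\omega\underline u$, because $\omega_F$ is closed and $\omega_F^2=0$.

\subsection{Local estimates}
A metric $\omega$ has \emph{bounded geometry at scale $r$} near a point if there is a local biholomorphism from the unit ball, centered at that point, which pulls $r^{-2}\omega$ back to a metric uniformly equivalent to $\omega_{\Euc}$ with uniformly bounded derivatives. For Ricci-flat metrics this follows from $|\Rm|\leq Cr^{-2}$ \cite[Proposition 1.2]{TY}.

If a base metric $\omega$ has bounded geometry at scale $r$ in a chart with smooth fibers, then so does $\omega+t\omega_F$, for every $t$. To see this, move the point to $(\tau,z)=(i,0)$ by a symmetry of $\omega_F$, dilate $z$ by $rt^{-1/2}$, and bound the derivatives of $\tau$ by the Schwarz lemma.

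\begin{lemma}\label{lem:local}
Let $\omega'$ be a K\"ahler metric on the unit ball of $\C^n$, uniformly equivalent to $\omega_{\Euc}$ and with bounded derivatives. Let $\omega=\omega'+\ddc u$ be K\"ahler, with $\omega^n=e^F\omega'^n$.
\begin{enumerate}
\item \textup{(Savin \cite{Sa})} If $\|u\|_{C^0}+\|F\|_{C^1}$ is small and $F$ has bounded derivatives, then $\|u\|_{C^{j+2}(B_{1/2})}\leq C_j(\|u\|_{C^0}+\|F\|_{C^{j+1}})$.
\item \textup{(B\l ocki \cite{Bl})} If $F\leq C$ and $u$ attains its minimum at the center, then $\{u\leq\min u+1\}$ has measure at least $c>0$.
\end{enumerate}
\end{lemma}

Savin's theorem gives the $C^{2,\alpha}$ estimate in (1) when $F=0$. The general case reduces to this by correcting $\omega'$ with the implicit function theorem, and the rest is Schauder theory. Part (2) is the Alexandrov-Bakelman-Pucci estimate for a local potential of $\omega$.

\subsection{The ALG metrics}
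On $M_a$ let $\Omega=db\wedge dx/y$ and $\eta_a^{\semi}=\ddc\phi(a,\cdot)+\omega_F$. Then $(\eta_a^{\semi})^2=\Omega\wedge\bar\Omega$.

\begin{proposition}\label{prop:ALG}
There is a unique K\"ahler form $\eta_a=\chi+\ddc G_a$ on $M_a$, with $G_a$ smooth, such that $\eta_a^2=\Omega\wedge\bar\Omega$ and
\[
u_a:=G_a-\psi-\phi(a,\cdot)=O(\log|b|)\qquad\text{as }b\to\infty.
\]
It is complete. After adding a constant to $G_a$ we have $|u_a|\leq C\ell$, with $C$ independent of $a$.
\end{proposition}

\begin{proof}
\emph{Existence.} Let $\zeta(b)$ be a cutoff function which vanishes near the singular values and equals $1$ near infinity. The form $\chi+\ddc(\zeta(\psi+\phi))$ is positive on the fibers and equals $\eta_a^{\semi}$ near infinity. Adding a large, compactly supported, radial form from the base gives a K\"ahler form $\eta'$. The base has infinite area, so a further radial form supported far out arranges $\int(\eta'^2-\Omega\wedge\bar\Omega)=0$ without destroying positivity.

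We use the theorem of Tian-Yau and Hein \cite[Proposition 4.1]{H1}. On a complete K\"ahler surface of bounded geometry satisfying Hein's condition SOB(2), it solves $(\eta'+\ddc u)^2=e^F\eta'^2$, with $u$ bounded in $C^4$, whenever $F$ has compact support and $\int(e^F-1)\eta'^2=0$. The condition asks for connected annuli, uniformly quadratic volume growth and $\Ric\geq-Cr^{-2}$. It holds here, since $\eta'$ is Ricci-flat near infinity and asymptotic to a flat torus bundle over a cone. We obtain a complete $\eta_a$ with $u_a=c_0\log|b|+O(1)$.

\emph{Upper bound.} Off the singular fibers, the arithmetic-geometric mean inequality gives
\[
\Delta_{\eta_a}u_a\leq0\leq\Delta_{\eta_a^{\semi}}u_a .
\]
Fix $K$ with $|\psi|\leq(K-1)\ell$. The superharmonic function $u_a-K\log|\DD|$ tends to $+\infty$ at the singular fibers. It cannot also do so at infinity, so $c_0\leq2K$. The function $v=\underline u_a+K\log|\DD|$ is subharmonic on $\C$, and its Riesz mass is $c_0+2K\in[0,4K]$.

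Let $R_0=C(1+|a|)^{3/2}$ with $C$ large, and normalize $v$ to have mean zero on $|b|=R_0$. For $R\geq R_0$, the Riesz representation and Jensen's inequality give
\begin{equation}\label{eq:riesz}
\sup_{|b|\leq10R}v\leq C\log R,\qquad\fint_{|b|\leq10R}e^{-v/4K}\leq C.
\end{equation}
With \eqref{eq:fiber} this proves $u_a\leq C\ell$.

\emph{Lower bound.} Let $\xi$ be smooth and convex, with $\xi=0$ on $(-\infty,0]$ and $\xi'=1$ on $[1,\infty)$. The function
\[
\tilde u=u_a-K\log|\DD|+5K\xi(\log|b/R|)
\]
tends to $+\infty$ at the singular fibers and at infinity. It is superharmonic outside $\{R\leq|b|\leq eR\}$, so its minimum is attained in that set. There $\im\tau$ is bounded, and $\eta_a^{\semi}-5K\ddc\xi$ has bounded geometry at scale $1$ and injectivity radius bounded below. By Lemma \ref{lem:local}(2), $u_a\leq\min\tilde u+C\log R$ on a set of definite volume.

On the other hand, \eqref{eq:riesz} and the exponential integrability on the fibers give $\int e^{-cu_a}\leq R^C$ over $\{R/2\leq|b|\leq10R\}$. Hence $\min\tilde u\geq-C\log R$. Taking $R=\max(R_0,|b|)$ proves $u_a\geq-C\ell$.

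\emph{Uniqueness.} Two solutions $\eta,\tilde\eta$ differ by $\ddc u$, where $u$ is smooth and $(\eta+\tilde\eta)\wedge\ddc u=0$. By Lemma \ref{lem:local}(1) both are uniformly equivalent to $\eta_a^{\semi}$ near infinity. The preimage of a large circle $|b|=R/2$ is covered by a bounded number of charts of bounded geometry lying over $R/4<|b|<R$. The Harnack inequality in these charts and the maximum principle give
\begin{equation}\label{eq:annulus}
\osc_{|b|\leq R/2}u\leq(1-c)\osc_{|b|\leq R}u .
\end{equation}
Since $u$ grows logarithmically, it is constant.
\end{proof}

By uniqueness and \eqref{eq:scale}, the isometry class of $\eta_a$ depends only on $|a|$. Let $\rho_a$ be the distance to the singular values in the base metric $\ddc\phi(a,\cdot)$. This metric has bounded geometry at scale $\rho_a$, as one checks for $a=0$ and $a=1$ and then rescales. Lemma \ref{lem:local}(1) gives
\begin{equation}\label{eq:ALGsf}
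|\nabla^j(\eta_a-\eta_a^{\semi})|+|\nabla^{j+2}u_a|\leq C_j\,\ell\,\rho_a^{-j-2}\qquad\text{where }\rho_a^2\geq C\ell,
\end{equation}
and also $|\nabla u_a|\leq C\ell/\rho_a$ there.

\subsection{The Ooguri-Vafa limit}
Let $|a|$ be large and put $L=|a|^{5/4}$. Near a singular value, $w=2I_1$ is a coordinate on the disc $|w|\leq cL$, in which
\[
\Omega=dw\wedge dz,\qquad\phi_{w\bar w}=\im\tau=\tfrac1{2\pi}\log(L/|w|)+O(1).
\]
With $K_0$ the modified Bessel function, define
\[
F(w,\mu)=\mu^2\im\tau-\phi-\frac1{4\pi^3}\sum_{k\neq0}\frac{(-1)^k}{k^2}K_0(2\sqrt2\pi|kw|)e^{2\pi ik\mu}.
\]
Then $F$ is harmonic in the Euclidean coordinates $(\sqrt2w,\mu)\in\R^3$ for $w\neq0$. By Poisson summation, $V=F_{\mu\mu}/2$ is the periodic potential with poles at $w=0$, $\mu\in\frac12+\Z$. If $d$ is the distance to the poles,
\begin{equation}\label{eq:V}
V=\frac1{2\pi}\log\frac L{1+|w|}+\frac1{4\pi d}+O(1)>0.
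\end{equation}
The Legendre transform defines
\[
\eta^{\OV}=\ddc\sup_\mu\,(2\mu\im z-F).
\]
It has volume form $\Omega\wedge\bar\Omega$, and it is the Gibbons-Hawking metric $V(d\mu^2+2|dw|^2)+V^{-1}\theta^2$, where the connection form $\theta$ has period one. This is the Ooguri-Vafa metric of \cite[\S3]{GW}. Since $F(w,\mu)-F(w,0)$ is smooth for $|\mu|<1/2$, the metric extends over the smooth part of the nodal fiber of $M_a$, and the pole fills in the node.

Without the Bessel series the same formula gives $\eta_a^{\semi}$. The Legendre transform preserves sup-norm distances, so
\[
\eta^{\OV}=\eta_a^{\semi}+\ddc u^{\OV},\qquad|u^{\OV}|\leq C(1+\log^+|w|^{-1}).
\]
Put $V_\infty=\frac1{2\pi}\log L$. By \eqref{eq:V}, the metric $V_\infty\eta^{\OV}$ converges near a pole to the Taub-NUT metric with potential $1+1/(4\pi d)$ as $a\to\infty$. On $|w|\leq2L^{1/2}$, the gradient estimate for the positive harmonic function $V$ gives
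\begin{equation}\label{eq:OVcurv}
|\Rm(\eta^{\OV})|\leq C/(Vd^2).
\end{equation}
In particular $\eta^{\OV}$ has bounded geometry at scale $V_\infty^{-1/2}$ there.

\begin{proposition}\label{prop:OV}
For $a$ in a compact set, the metrics $\eta_a$ have uniformly bounded geometry at scale $1$, and they depend continuously on $a$ in $C^\infty_{\rm loc}$. For large $|a|$,
\[
|\nabla^j(\eta_a-\eta^{\OV})|\leq C_j|a|^{-\gamma}\qquad\text{on }\{|w|\leq L^{1/2}\}.
\]
\end{proposition}

\begin{proof}
For bounded $a$, \eqref{eq:ALGsf} controls $\eta_a$ outside a fixed compact set. Inside it, $G_a$ is bounded in $L^1$. It is therefore bounded above by the sub-mean value inequality, and below by Lemma \ref{lem:local}(2). Yau's second order estimate and the Evans-Krylov theorem give all higher bounds. Continuity follows from uniqueness.

Now let $|a|$ be large. Off the nodal fiber, $u_a-u^{\OV}$ is a potential for the smooth form $\eta_a-\eta^{\OV}$, and it has logarithmic growth. That fiber is irreducible, so $u=u_a-u^{\OV}-c_1\log|w|$ is smooth for some $|c_1|\leq C$. On $|w|=cL$ we have $|u|\leq C\log|a|$. Both metrics are uniformly equivalent to $\eta_a^{\semi}$ for $|w|\geq L^{1/2}$, so the proof of \eqref{eq:annulus} applies to the discs $|w|\leq R$ with $4L^{1/2}\leq R\leq cL$. Iterating gives $\osc u\leq C|a|^{-\gamma}$ on $|w|\leq2L^{1/2}$. We conclude by Lemma \ref{lem:local}(1) at scale $V_\infty^{-1/2}$.
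\end{proof}

Together with \eqref{eq:ALGsf} and \eqref{eq:V}, this has two consequences.
\begin{itemize}
\item[(M1)] The metric $\eta_a$ has bounded geometry at scale $\log(2+|a|)^{-1/2}$.
\item[(M2)] For $r\geq C\log(2+|a|)^{1/2}$, the preimage of a base ball of radius $r$ about a singular value lies between the $\eta_a$-balls of radii $r/C$ and $Cr$ about any point of that singular fiber.
\end{itemize}

\section{Metric ansatz for the collapsing problem}\label{S3}

We use the following known facts \cite{T1,T2,ST}. The metrics $\omega_t$ have uniformly bounded diameter and satisfy $\omega_t\geq c\,\omega_B$. Their limit $\omega_0\in[\omega_B]$ has bounded potentials and is K\"ahler on $B\setminus D$. Its volume form is the push-forward of the Calabi-Yau volume form, up to a constant. In local coordinates $\det\omega_0=e^hA$ with $h$ pluriharmonic. Hence
\begin{equation}\label{eq:crude}
c\,\omega_B\leq\omega_0\leq CA\,\omega_B,\qquad\Ric(\omega_0)=-\ddc\log A .
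\end{equation}

\subsection{Charts along the discriminant}
We attach to each $p\in D$ coordinates $(s,b)\in\C^{m-1}\times\C$ with $p=(0,b_0)$, a number $a_0$ and a radius $r_p$.

\emph{Cusp charts.} If $p\in Z$, take $s_1=a=f_4$ and $b=f_6$. Put $a_0=b_0=0$, and let $r_p$ be a small constant.

\emph{Product charts.} If $p\notin Z$, choose a frame of $K_B$ in which $f_4$ is a constant $a_0$, and take $b=f_6$. The fibration is then $\C^{m-1}\times M_{a_0}$. Away from $Z$ we use finitely many such charts, translated in $s$. Near $Z$ we start from a cusp chart, put $a_0=a(p)$, translate $s$, and replace $b$ by $(a_0/a)^{3/2}b$. This adds $\frac52\log|a/a_0|$ to $h$. In both cases $|a_0|\asymp|f_4(p)|$, and we put $r_p=c|f_4(p)|$ with $c$ small.

For $r\leq10r_p$ define $\beta(r)$ and a polydisc $P_r=P_r(p)$ by
\[
\int_{|b-b_0|<\beta(r)}A(a_0,b)\,d^2b=r^2,\qquad P_r=\{|s|<r,\ |b-b_0|<\beta(r)\}.
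\]
In a cusp chart $\beta(r)$ is a constant multiple of $r^{6/5}$. The \emph{normalized picture} at scale $r\leq r_p$ uses the coordinates $s/r$ and $(b-b_0)/\beta(r)$, the metric $r^{-2}\omega_0$, and the density $\hat A=(\beta(r)/r)^2A$. The following properties are read off from \eqref{eq:periods}.
\begin{itemize}
\item On $P_{2r}$ we have $\hat A\geq c$ and $|h-h(p)|\leq Cr/r_p$, and $\hat A$ is bounded in $L^4$ on each disc $\{s=\text{const}\}$. Consequently $\beta(\theta r)\leq C\theta\beta(r)$ for $\theta\leq1$.
\item In a product chart $D$ consists of at most two hyperplanes $\{b=\text{const}\}$. In a cusp chart it lies within normalized distance $Cr^{3/10}$ of $\{b=0\}$. At a definite distance from $D$, all derivatives of $\hat A$ are bounded.
\item If $r/r_p\to0$, a subsequence of the $\hat A$ converges to a function of $b$ alone, in $L^3$ and smoothly off at most two such hyperplanes.
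\end{itemize}

\begin{lemma}\label{lem:moser}
Let $\omega$ be K\"ahler off $D$ on a coordinate polydisc. Suppose $\omega\geq c\,\omega_{\Euc}$ and that $\det\omega$ is bounded in $L^4$ on each disc $\{s=\text{const}\}$. Let $T\asymp\omega^{m-1}$ be a closed form. Then Moser's local boundedness estimate and weak Harnack inequality hold uniformly for the operator $v\mapsto\ddc v\wedge T/\omega^m$ with bounded right hand side. They apply to subsolutions off $D$ that are bounded above, and to supersolutions that are bounded below.

If $v$ is bounded above on $B\setminus D$ and $\Delta_{\omega_0}v\geq-1$, then $\sup v\leq\fint v\,\omega_0^m+C$.
\end{lemma}

\begin{proof}
We have $\int|\nabla v|^2\omega^m\geq c\int|\nabla v|^2\omega_{\Euc}^m$, and Euclidean cutoff functions have bounded gradient. A Euclidean ball of radius $r$ has $\omega^m$-measure at most $Cr^{2m-1/2}$. By Adams' trace inequality \cite[Theorem 7.2.2]{AH}, $W^{1,2}$ therefore embeds in $L^q(\omega^m)$ for some $q>2$. This gives the Sobolev and Poincar\'e inequalities on which Moser's proof rests. Globally on $B$ they give a lower bound for the Green function, which is the last assertion. To remove $D$, add $\pm\delta\log|\DD|$ to $v$, truncate, and let $\delta\to0$.
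\end{proof}

\subsection{Two-sided bounds for the limit metric}
In a cusp chart put $q=3b/2a$ where $|a|^3\geq|b|^2$, and $q=0$ elsewhere. In a product chart put $q=0$. Let $\vartheta=A^{1/2}(db-q\,ds_1)$.

\begin{proposition}\label{prop:twosided}
On $P_{2r_p}$ we have $\omega_0\asymp\ddc|s|^2+i\vartheta\wedge\bar\vartheta$, uniformly in $p$. There are uniformly bounded subharmonic functions $v_1,\dots,v_{m-1}$ with $v_j=\log|\p_{s_j}|^2$. The one exception is $v_1$ in a cusp chart, for which this holds up to $O(|b|^{1/12})$ on $\{|a|^3<|b|^2/4\}$.
\end{proposition}

\begin{proof}
For a holomorphic vector field $W$, the Bochner formula gives
\[
\Delta\log|W|^2\geq-\Ric(W,\bar W)/|W|^2 .
\]
Except for $j=1$ in a cusp chart, $\p_{s_j}A=0$, so $v_j=\log|\p_{s_j}|^2$ is subharmonic.

In a cusp chart we combine two fields. The field $W=\p_a+\frac{3b}{2a}\p_b$ is a holomorphic multiple of the generator of \eqref{eq:scale}, so $\Ric(W,\bar W)=0$. Hence
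\[
v'=\log|W|^2+|2a^3|^{1/24}
\]
is subharmonic on $\{4|a|^3>|b|^2\}\setminus D$.

On $\{|a|^3<|b|^2\}$, homogeneity gives $A\asymp|b|^{-1/3}$ and $\Ric(\p_a,\bar\p_a)\leq C|b|^{-4/3}$. Now $|db|^2$ is the Gram determinant of the $\p_{s_j}$ divided by $\det\omega_0$, so $|db|^2\geq c/A$ by \eqref{eq:crude}. Thus $\Delta|b|^{1/12}\geq c|b|^{-19/12}$, which dominates $|b|^{-4/3}$. Therefore
\[
v''=\log|\p_a|^2+|b|^{1/12}
\]
is subharmonic on this set near $Z$.

On the overlap, \eqref{eq:crude} gives $|W-\p_a|\leq C|b/a|A^{1/2}\leq C|b|^{1/6}$, which is negligible compared with $|b|^{1/12}$. So $v'>v''$ near $|a|^3=|b|^2$, and $v''>v'$ near $4|a|^3=|b|^2$. Hence $v_1=\max(v',v'')$, with each function used where it is defined, is subharmonic off $D$.

In cusp charts, and in the fixed product charts, \eqref{eq:crude} gives $-C\leq v_j\leq\log A+C$. For $\delta>0$ the function $(v_j+\delta\log|\DD|)_+$ vanishes near $D\setminus Z$ and is at most $C_\delta(1+|\log\nu|)$. A cutoff at Euclidean distance $r$ from $Z$ has energy $O(r^{-2}r^{7/2})$, which tends to zero faster than any power of $1/|\log r|$. So Moser's iteration applies to this function, and it bounds $v_j$ above in terms of $\|\log A\|_{L^2}$.

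The frame dual to $(ds,\vartheta)$ now has bounded length, and its Gram determinant is comparable to $1$. This proves the equivalence in these charts. In a product chart near $Z$, the field $\p_{s_1}$ is $W$. It is bounded on $P_{2r_p}$, because $|b|\leq C|a_0|^{6/5}$ there, and the same conclusion follows.
\end{proof}

In a cusp chart we also have
\begin{equation}\label{eq:ddphi}
\ddc\phi=i\vartheta\wedge\bar\vartheta+O(\nu),
\end{equation}
with the error measured in $\omega_0$. Where $q=0$ this follows from homogeneity. Elsewhere, Euler's identity $W\phi=5\phi/4a$ and \eqref{eq:periods} give $\phi_{W\bar W}=O(\nu^2)$ and $\phi_{W\bar b}=O(1)$, while $A^{-1/2}=O(\nu)$. This proves the first assertion of Theorem \ref{thm:base}.

In every normalized picture we now have $c\,\omega_{\Euc}\leq\omega_0\leq C\hat A\,\omega_{\Euc}$. So Lemma \ref{lem:moser} applies at all scales, and suitably chosen potentials are bounded in $C^{1,1/2}$. By Morrey's lemma, the normalized distance lies between $c\,d_{\Euc}$ and $Cd_{\Euc}^{3/4}$. We deduce the following.
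\begin{itemize}
\item[(B1)] $B(p,r/C)\subset P_r(p)\subset B(p,Cr)$.
\item[(B2)] If $r$ is small and $\rho(p')\leq r$, then $B(p',r)\subset P_{Cr}(p)$ for some $p\in D$ with $Cr\leq r_p$. Indeed, take the nearest $p\in D$. If $r_p$ is too small, then $|f_4(p)|\leq Cr$, and a nearby point of $Z$ works.
\item[(B3)] The metric $\omega_0$ has bounded geometry at scale $\rho$, by (B2) and the Evans-Krylov theorem. Also $\log(1/|\DD|)\leq C(1+|\log\rho|)$.
\item[(B4)] The fraction of the volume of $P_r$ in $\{\rho<\delta r\}$ tends to zero with $\delta$. Any two points of $P_r\cap\{\rho\geq\delta r\}$ are joined by a path of length at most $C_\delta r$ inside $\{\rho\geq r/C_\delta\}$.
\end{itemize}

\subsection{Expansion of the potential}
In a chart at $p$, a \emph{model potential} is a function
\[
\Phi=H\big(s+(b-b_0)\mathbf c\big)+\kappa\phi,\qquad\kappa\det H=e^{h(p)},
\]
where $H$ is a positive Hermitian form and $\mathbf c\in\C^{m-1}$. Here $\phi$ means $\phi(a_0,b)$ in a product chart and $\phi(s_1,b)$ in a cusp chart. We call $\Phi$ \emph{bounded at scale $r$} if $H\asymp1$ and $|\mathbf c|\beta(r)\leq Cr$. In that case, if $r/r_p$ is small,
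\begin{equation}\label{eq:modelvol}
\ddc\Phi\asymp\omega_0,\qquad(\ddc\Phi)^m=\big(1+O((r/r_p)^{1/5})\big)\omega_0^m\quad\text{on }P_r .
\end{equation}
In a product chart the only error comes from $h$. In a cusp chart one uses \eqref{eq:ddphi} together with $\nu+|q\mathbf c|\leq Cr^{1/5}$.

\begin{proposition}\label{prop:expansion}
There is $\alpha\in(0,1/5)$ with the following property. For all $p\in D$ and $r\leq r_p$ there are a potential $\varphi$ of $\omega_0$ on $P_r$ and a model $\Phi$, bounded at scale $r$, with
\[
|\varphi-\Phi|\leq Cr^2(r/r_p)^\alpha .
\]
For $p\in Z$ one may instead take $\Phi=H(s)+\kappa\phi(0,b)$, with $H$ and $\kappa$ independent of $r$.
\end{proposition}

\begin{proof}
Let $e(r)$ be the infimum of $r^{-2}\sup_{P_r}|\varphi-\Phi|$ over all potentials and models. When this quantity and $r/r_p$ are small, $\Phi$ is automatically bounded at scale $r$. One sees this by averaging the two Hessians against a bump function.

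\emph{Step 1. For each $\delta>0$ there is $c_\delta>0$ such that, for every $p$, we have $e(r)\leq\delta$ for some $r\in[c_\delta r_p,\delta r_p]$.}

Suppose this fails at points $p_i$ with constants $c_i\to0$. The function $\sum_j\sup_{P_r}v_j$ is bounded and monotone in $r$. So there are $r_i\in[c_i^{1/2}r_{p_i},c_i^{1/4}r_{p_i}]$ for which its increment between $r_i/2$ and $r_i$ tends to zero. By the weak Harnack inequality, each $v_j$ is asymptotically constant in measure on $P_{r_i/2}$.

Pass to a limit of the normalized pictures. The potentials converge uniformly, and by the Evans-Krylov theorem the metrics converge smoothly off at most two hyperplanes. In the limit $|\p_{s_j}|$ is constant and $\Ric(\p_{s_j},\cdot)=0$. By the Bochner formula $\p_{s_j}$ is parallel. The dual $(1,0)$-forms are then closed and holomorphic, so the limit metric is
\[
\ddc\big(H(s+\mathbf F(b))+\kappa\hat\phi\big),\qquad\hat\phi_{b\bar b}=\hat A,
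\]
where $\mathbf F$ is holomorphic and $\mathbf F(0)=0$. The derivative $\mathbf F'$ has no poles, since $|\mathbf F'|^2\leq C\hat A$. On $P_\theta$ we have $|s|+|b|\leq C\theta$, so replacing $\mathbf F$ by its linear part costs $O(\theta^3)$. Hence $e(\theta r_i)\leq C\theta+o(1)$, which is a contradiction for small $\theta$.

\emph{Step 2. There are $\theta,\delta>0$ such that $e(\theta r)\leq E/2$ whenever $E:=\max\{e(r),(r/r_p)^{1/10}\}\leq\delta$.}

Take a sequence with $E_i\to0$. In the normalized pictures choose $\varphi_i,\Phi_i$ so that $u_i=(\varphi_i-\Phi_i)/E_i$ satisfies $|u_i|\leq2$. By \eqref{eq:modelvol},
\begin{equation}\label{eq:lin}
\ddc u_i\wedge T_i=o(1)\,\omega_0^m,\qquad T_i=\sum_{k=0}^{m-1}\omega_0^k\wedge(\ddc\Phi_i)^{m-1-k}.
\end{equation}
Off the limiting hyperplanes, a subsequence converges locally uniformly to a bounded function $u$ which is harmonic for the limiting model. After a linear change of coordinates that model is $|s|^2+\kappa\hat\phi$, so
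\[
u_{b\bar b}+\kappa\hat A\,\Delta_su=0 .
\]
This equation is invariant under translation in $s$. Applying the Caccioppoli inequality and Lemma \ref{lem:moser} to difference quotients bounds all $s$-derivatives of $u$. As $\hat A\in L^4$, the equation then shows that they are $C^{1,1/2}$ in $b$.

Let $Q$ be the complex Hessian of $u$ in $s$ at the origin. On $P_{2\theta}$, the function $u(0,b)+\kappa(\tr Q)\hat\phi$ has $\p_b\p_{\bar b}$ of size $O(\theta\hat A)$. By the $L^4$ bound at scale $\theta$, it is harmonic up to $O(\theta^3)$. Taylor expansion in $s$ now gives
\[
u=\text{pluriharmonic}+Q(s)+2\re\langle s,b\,\mathbf c'\rangle-\kappa(\tr Q)\hat\phi+O(\theta^{5/2})\quad\text{on }P_{2\theta}
\]
for some $\mathbf c'\in\C^{m-1}$. The three middle terms form a tangent vector to the family of models.

Move $\Phi_i$ by $E_i$ times this vector, and subtract $E_i$ times the pluriharmonic term from $\varphi_i$. The new functions $u_i$ are bounded and satisfy an equation of the form \eqref{eq:lin}. Their mean square on $P_{2\theta}$ is at most $C\theta^5+o(1)$. Lemma \ref{lem:moser} at scale $\theta r_i$ gives $e(\theta r_i)\leq(C\theta^{1/2}+o(1))E_i$. This proves Step 2.

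Iterating Step 2 from the scale found in Step 1 proves the first assertion.

If $p\in Z$, then $|\phi(s_1,b)-\phi(0,b)|\leq Cr^{11/5}$ on $P_r$, by \eqref{eq:periods}. Comparing the models at scales $r$ and $r/2$ shows that $H$ and $\kappa$ change by $O(r^\alpha)$, so they converge at that rate. The normalized shear $\mathbf c\beta(r)/r$ is multiplied by $2^{-1/5}$, up to $O(r^\alpha)$. It is therefore $O(r^\alpha)$.
\end{proof}

Since $\phi(0,b)$ is a multiple of $|b|^{5/3}$, this completes the proof of Theorem \ref{thm:base}.

\subsection{The semi-flat region}
Fix a Hermitian metric on $-12K_B$ with $|\DD|\leq1/e$, and put $\ell_B=-\log|\DD|$. Choose a smooth metric on $\mathcal O_X(\sigma)$. As in \eqref{eq:neron}, comparing it with the N\'eron metric gives a function $\psi_X$ with $|\psi_X|\leq C\ell_B$. Off the singular fibers we can write
\[
\omega_t=\omega_t^{\semi}+\ddc\varphi_t,\qquad\omega_t^{m+1}=(1+O(t))\,(\omega_t^{\semi})^{m+1},
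\]
and the factor $1+O(t)$ is a constant. Here $\varphi_t+t\psi_X$ is a smooth function minus the potential of $\omega_0$. We normalize $\varphi_t$ to have mean zero.

\begin{proposition}\label{prop:potential}
We have $|\varphi_t|\leq Ct\ell_B$.
\end{proposition}

\begin{proof}
For a large fixed $K$, the functions $\varphi^\pm=\varphi_t\pm Kt\ell_B$ tend to $\pm\infty$ at the singular fibers. Since $|\ddc\ell_B|\leq C\omega_0$ off $D$,
\[
\ddc\varphi^+\leq\omega_t-(1-Ct)\omega_t^{\semi},\qquad\ddc\varphi^-\geq\omega_t-(1+Ct)\omega_t^{\semi}.
\]
The arithmetic-geometric mean inequality gives $\Delta_{\omega_t}\varphi^+\leq Ct$ and $\Delta_{\omega_t^{\semi}}\varphi^-\geq-Ct$. Both functions have mean $O(t)$.

The metric $\omega_t$ is Ricci-flat with bounded diameter, so the standard lower bound for its Green function gives $\varphi^+\geq-Ct$. Averaging the second inequality over the fibers gives $\Delta_{\omega_0}\underline{\varphi^-}\geq-Ct$, so $\underline{\varphi^-}\leq Ct$ by Lemma \ref{lem:moser}. Finally, \eqref{eq:fiber} gives $\varphi_t\leq\underline{\varphi_t}+Ct\ell_B$.
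\end{proof}

By (B3) and Lemma \ref{lem:local}(1), we conclude that
\begin{equation}\label{eq:sf}
|\nabla^j(\omega_t-\omega_t^{\semi})|\leq C_j\,t\log(1/t)\,\rho^{-j-2}\qquad\text{where }\rho^2\geq Ct\log(1/t).
\end{equation}
This proves Theorem \ref{thm:main}(1).

\section{A comparison theorem}\label{S4}

\subsection{Distances near the singular fibers}
Put $U_r=U_r(p)=\Pi^{-1}P_r(p)$, so that $\Vol U_r\asymp tr^{2m}$. Let $\rho_t=t^{1/2}\log(1/t)$, and write $B_t$ for balls of $\omega_t$. On $\{\rho\geq\rho_t/C\}$ we have $\omega_t\asymp\omega_t^{\semi}$, and the fibers have diameter at most $\rho_t$.

\begin{lemma}\label{lem:dist}
There is $K$ such that, for $p\in D$, $x\in\Pi^{-1}(p)$ and $K\rho_t\leq r\leq r_p/K$,
\[
B_t(x,r/K)\subset U_r(p)\subset B_t(x,Kr).
\]
\end{lemma}

\begin{proof}
In the normalized picture there is an annulus in $b$, of definite width and at a definite distance from $D$, which separates $|b|\leq1/4$ from $|b|\geq1$. A path from $U_{r/C}$ to the complement of $U_r$ either crosses this annulus, where $\omega_t\asymp\omega_t^{\semi}$, or changes $s$ by $r/2$. Since $\omega_t\geq c\,\omega_B$, its length is at least $cr$ in both cases. This gives the first inclusion.

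Let $\mathcal G=\{\rho\geq\rho_t\}\subset X$. Fix $\delta$ so that $\{\rho\geq\delta r\}$ contains half the volume of every $U_r$. Applying (B2) and (B4) at successive dyadic scales shows that every point of $\mathcal G\cap U_r$ is within $\omega_t$-distance $Cr$ of every point of that half.

It remains to show that every point of $X$ is within distance $C\rho_t$ of $\mathcal G$. Otherwise there is a sequence of points $x$ whose distance $d$ to $\mathcal G$ satisfies $d/\rho_t\to\infty$. The complement of $\mathcal G$ carries a vanishing fraction of the volume, so $d\to0$ by the Bishop-Gromov inequality. Let $x'\in\mathcal G$ be a nearest point to $x$. By (B2) and the first paragraph, $B_t(x',2d)\subset U_r(p')$ for some $p'$ and some $r\asymp d$.

The ball $B_t(x,d)$ lies in $U_r(p')\setminus\mathcal G$, so by (B4) it fills a vanishing fraction of $U_r(p')$. But $B_t(x,Cd)$ contains half of $U_r(p')$. This contradicts the Bishop-Gromov inequality.
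\end{proof}

\subsection{Decay of oscillation}

\begin{lemma}\label{lem:osc}
Let $\omega_1=\omega_2+\ddc u$ be K\"ahler metrics in dimension $n$, each uniformly equivalent to a Ricci-flat metric, with $u$ smooth and $|\log(\omega_1^n/\omega_2^n)|\leq\delta\leq1$. Let $U_r$, $r_0\leq r\leq R$, be nested relatively compact open sets. Suppose that $\Vol U_{2r}\leq K\Vol U_r$, and that $B(x,r/K)\subset U_r\subset B(x,Kr)$ for both metrics. If $R/r_0$ is large, then
\[
\osc_{U_{r_0}}u\leq C\Big(\frac{r_0}R\Big)^\gamma\fint_{U_R}|u|+C\delta R^2 .
\]
\end{lemma}

\begin{proof}
We have $\Delta_1u\leq C\delta$ and $\Delta_2u\geq-C\delta$. The scale invariant local maximum principle and weak Harnack inequality hold for any metric uniformly equivalent to one with $\Ric\geq0$ \cite{SC}. The former, applied to $-u$ in $\omega_1$ and to $u$ in $\omega_2$, gives
\[
\sup_{U_{R/C}}|u|\leq C\fint_{U_R}|u|+C\delta R^2 .
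\]
Let $r'=Cr$. Apply the weak Harnack inequality to $u-\inf_{U_{r'}}u$ in $\omega_1$, and to $\sup_{U_{r'}}u-u$ in $\omega_2$. The two volume forms are comparable, so adding the results gives
\[
\osc_{U_{r'}}u\leq C\Big(\osc_{U_{r'}}u-\osc_{U_r}u\Big)+C\delta r^2 .
\]
The lemma follows by iteration.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}
With $\alpha$ from Proposition \ref{prop:expansion}, put
\[
\epsilon_1=\alpha/100,\qquad\epsilon_2=\alpha\epsilon_1/10,\qquad\epsilon=\epsilon_2/4 .
\]
We divide $D$ into two regions.

\subsubsection*{Region I: $|f_4(p)|\geq t^{1/2-\epsilon_1}$}
Use the product chart at $p$, with $R=t^{1/2-\epsilon_2}$ and $r_0=t^{1/2-\epsilon_2/2}$. Then $R/r_p\leq Ct^{\epsilon_1/2}$. Proposition \ref{prop:expansion} provides $\varphi$ and $\Phi$ with $|\varphi-\Phi|\leq Ct^{1+\epsilon_2}$ on $P_R$.

Put $\lambda=(\kappa/t)^{1/10}$ and $a=\lambda^4a_0$, so that $|a|\asymp t^{-2/5}|f_4(p)|$. Define a holomorphic embedding $\Psi:U_R\to\C^{m-1}\times M_a$. Its first component is $t^{-1/2}H^{1/2}(s+(b-b_0)\mathbf c)$, and its second is the scaling \eqref{eq:scale}. Then
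\[
\omega':=t\,\Psi^*(\omega_{\Euc}+\eta_a)=\ddc\Phi+t\omega_F+t\,\ddc u_a ,
\]
and so
\[
\omega_t=\omega'+\ddc u,\qquad u=\varphi_t+(\varphi-\Phi)-tu_a .
\]
The function $u$ is smooth on all of $U_R$. Indeed, the potentials of $\omega_0$ cancel, as do the terms $\kappa\phi$, and $\psi-\psi_X$ is smooth because it compares two smooth metrics on $\mathcal O(\sigma)$.

Propositions \ref{prop:ALG} and \ref{prop:potential} give $|u|\leq Ct(\log(1/t)+\ell_B)$. Hence $\fint_{U_R}|u|\leq Ct\log(1/t)$. The logarithm of the ratio of the two volume forms is $h-h(p)+O(t)$. It is pluriharmonic and of size $\delta\leq Ct^{\epsilon_1/2}$, so $\delta R^2\leq Ct^{1+\epsilon_2}$.

The sets $U_r$ are comparable to balls for $\omega_t$ by Lemma \ref{lem:dist}, and for $\omega'$ by (M2). Lemma \ref{lem:osc} now gives
\[
\osc_{U_{r_0}}u\leq Ct^{1+\gamma}.
\]
By (M1), $\omega'$ has bounded geometry at scale $(t/\log(1/t))^{1/2}$. Lemma \ref{lem:local}(1) at this scale proves the required estimate on $U_{r_0/2}$, and this set contains $\Pi^{-1}B(p,2t^{1/2-\epsilon})$.

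\subsubsection*{Region II: $|f_4(p)|<t^{1/2-\epsilon_1}$}
Here $t^{-2/5}|f_4(p)|\leq t^{1/20}$, and $p$ is within distance $Ct^{1/2-\epsilon_1}$ of a point of $Z$. Use the cusp chart at that point, with $R=t^{1/2-2\epsilon_1}$ and $r_0=t^{1/2-3\epsilon_1/2}$. For $\Phi=H(s)+\kappa\phi(0,b)$ we have $|\varphi-\Phi|\leq CR^{2+\alpha}\leq Ct^{1+\alpha/3}$.

Divide the metric by $t$, divide $s$ by $t^{1/2}$, and apply \eqref{eq:scale} with $\lambda=(\kappa/t)^{1/10}$. In the new coordinates $U_R$ is part of the family
\[
y^2=x^3+\delta_ts_1x+b,\qquad\delta_t=\kappa^{2/5}t^{1/10},\qquad|s|\leq\hat R:=t^{-2\epsilon_1},
\]
and $t^{-1}\Phi=H(s)+\phi(0,b)$. We transplant $\eta_0$ to this family.

The surfaces $M_a$, $|a|<1$, form a smooth family. Choose a connection on it which, for $|b|\geq2$, preserves $b$ and the real period coordinates. Radial parallel transport gives diffeomorphisms $\Theta_a:M_a\to M_0$. Let $\zeta(b)$ equal $1$ for $|b|\leq2$ and $0$ for $|b|\geq3$, and define a smooth function on the family by
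\[
\tilde G=\zeta\,G_0\circ\Theta_a+(1-\zeta)\big(\psi+\phi(0,b)+u_0\circ\Theta_a\big).
\]
It restricts to $G_0$ on $M_0$. Substituting $a=\delta_ts_1$, put
\[
\omega'=\ddc H(s)+\chi+\ddc\tilde G,\qquad\Psi=(H^{1/2}s,\Theta_a).
\]
We claim that $\Psi$ identifies $\omega'$, the complex structure and the holomorphic volume form with those of $\C^{m-1}\times M_0$, up to $O(\delta_t\hat R)$ in every $C^j$ norm. (The volume form is compared after a constant normalization.) For $|b|\leq3$ this is smooth dependence on $a$ over a compact set. For $|b|\geq3$, the map $\Psi$ preserves $b$ and $\omega_F$. The periods change by a relative error $O(|a||b|^{-2/3})$, and the derivatives of $u_0$ are bounded by \eqref{eq:ALGsf}. This proves the claim.

Now $t^{-1}\omega_t=\omega'+\ddc u$, where
\[
u=t^{-1}(\varphi_t+\varphi-\Phi)+\psi+\phi(0,b)-\tilde G .
\]
As in Region I, $u$ is smooth and $\fint_{U_R}|u|\leq C\log(1/t)$. The logarithm of the ratio of the volume forms is bounded, with all its derivatives, by a multiple of $\delta=\delta_t\hat R+R$. We have $\delta\hat R^2\leq Ct^{1/10-6\epsilon_1}$. Lemma \ref{lem:dist}, (M2) and Lemma \ref{lem:osc} give $\osc_{U_{r_0}}u\leq Ct^\gamma$. Lemma \ref{lem:local}(1) at scale $1$ completes the proof, with $a=0$. \qed

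\section{Bubble tree}\label{S5}

The geometry at a collision can now be read off scale by scale. Above the scales $|f_4|^{5/4}$ and $t^{1/2}$ one sees the cone of Theorem \ref{thm:base}. If $|f_4|\leq Ct^{2/5}$, the cone is resolved by an ALG space. If $|f_4|\gg t^{2/5}$, it separates into two Ooguri-Vafa necks, each ending in a Taub-NUT bubble. We check that no other bubbles occur.

\begin{proof}[Proof of Theorem \ref{thm:bubble}]
By Theorem \ref{thm:main}, \eqref{eq:ALGsf} and Proposition \ref{prop:OV}, we may pass to a subsequence along which $t_i^{-1}\omega_{t_i}$ has one of the following forms. In each case the description holds on balls about $x_i$ whose radii tend to infinity.
\begin{enumerate}
\item It is asymptotic to a semi-flat metric with fibers of area one, whose curvature tends to zero.
\item It converges to $\C^{m-1}\times M_a$ for some $a\in\C$.
\item It is asymptotic to $\C^{m-1}\times\eta^{\OV}$ with $|a_i|\to\infty$, and $x_i$ lies over $|w|\leq L^{1/2}/2$.
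\end{enumerate}
In case (3), multiply the metric further by $V_\infty$. If $x_i$ then stays at bounded distance from the poles, the limit is $\C^{m-1}\times$Taub-NUT. Otherwise the curvature tends to zero by \eqref{eq:OVcurv}, while the circle fibers have bounded length.

In all three normalizations the curvature is bounded. For each fixed $K\geq1$ and large $i$, the ball of radius $K$ has volume at most $CK^{2m+1}$. By the Bishop-Gromov inequality, the non-collapsing hypothesis therefore forces $r_i$ to be bounded in these units. So the limit at scale $r_i$ is smooth. It is flat, or it is a rescaling of one of the stated models.

The Taub-NUT limit occurs at the node over any fixed $p\in D\setminus Z$, and $M_0$ occurs over $Z$. To obtain $M_a$ with $a\neq0$, move $p$ along $D$ towards $Z$ through Region I, in steps of length $R/C$. Consecutive models approximate the same potential on a common polydisc, up to $o(R^2)$. So $H$, $\kappa$ and $|a_0|$ change by a factor $1+o(1)$ at each step, and so does $|a|$. Since $|a|$ passes from about $t^{-2/5}$ to about $t^{1/10-\epsilon_1}$, it approximates any given positive number.

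Finally we compute the curvature. The Taub-NUT metric with potential $1+k/d$ has $|\Rm|^2=24k^2(d+k)^{-6}$. For $k=1/4\pi$ the maximum of $|\Rm|$ is $32\sqrt6\,\pi^2$. By Proposition \ref{prop:OV}, \eqref{eq:ALGsf} and \eqref{eq:OVcurv},
\[
\max_{M_a}|\Rm(\eta_a)|=\big(32\sqrt6\,\pi^2+o(1)\big)\cdot\frac5{8\pi}\log|a|\qquad\text{as }a\to\infty,
\]
and this asymptotic value is reached at the nodes. On $\{\rho\geq t^{1/2-\epsilon}\}$ we have $|\Rm(\omega_t)|\leq C\rho^{-2}=o(t^{-1})$. Elsewhere Theorem \ref{thm:main}(2) applies with $|a|\leq Ct^{-2/5}$, and $|a|\asymp t^{-2/5}$ for fixed $p\notin Z$. Substituting $\log|a|=\frac25\log(1/t)+O(1)$ gives the constant $8\sqrt6\,\pi$.
\end{proof}

\begin{thebibliography}{GSVY}
\bibitem[AH]{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.
\bibitem[AD]{AD} P. Argyres and M. Douglas, \emph{New phenomena in $SU(3)$ supersymmetric gauge theory}, Nuclear Phys. B 448 (1995).
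\bibitem[Bl]{Bl} Z. B\l ocki, \emph{On the uniform estimate in the Calabi-Yau theorem, II}, Sci. China Math. 54 (2011).
\bibitem[dB]{dB} M. de Borbon, \emph{Singularities of plane complex curves and limits of K\"ahler metrics with cone singularities. I: Tangent cones}, arXiv:1607.08230.
\bibitem[CVZ]{CVZ} G. Chen, J. Viaclovsky and R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. 28 (2020).
\bibitem[CS]{CS} S.-K. Chiu and G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler metrics}, Duke Math. J. 172 (2023).
\bibitem[GSVY]{GSVY} B. Greene, A. Shapere, C. Vafa and S.-T. Yau, \emph{Stringy cosmic strings and noncompact Calabi-Yau manifolds}, Nuclear Phys. B 337 (1990).
\bibitem[GTZ1]{GTZ1} M. Gross, V. Tosatti and Y. Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. 162 (2013).
\bibitem[GTZ2]{GTZ2} M. Gross, V. Tosatti and Y. Zhang, \emph{Geometry of twisted K\"ahler-Einstein metrics and collapsing}, Comm. Math. Phys. 380 (2020).
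\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).
\bibitem[GP]{GP} H. Guenancia and M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
\bibitem[H1]{H1} H.-J. Hein, \emph{On gravitational instantons}, Ph.D. thesis, Princeton University, 2010.
\bibitem[H2]{H2} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem[HT]{HT} H.-J. Hein and V. Tosatti, \emph{Smooth asymptotics for collapsing Calabi-Yau metrics}, arXiv:2102.03978.
\bibitem[Li1]{Li1} Y. Li, \emph{A gluing construction of collapsing Calabi-Yau metrics on K3 fibred 3-folds}, Geom. Funct. Anal. 29 (2019).
\bibitem[Li2]{Li2} Y. Li, \emph{SYZ geometry for Calabi-Yau 3-folds: Taub-NUT and Ooguri-Vafa type metrics}, arXiv:1902.08770.
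\bibitem[OV]{OV} H. Ooguri and C. Vafa, \emph{Summing up Dirichlet instantons}, Phys. Rev. Lett. 77 (1996).
\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).
\bibitem[Sa]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem[Si]{Si} J. H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.
\bibitem[ST]{ST} J. Song and G. Tian, \emph{Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. 25 (2012).
\bibitem[STZ]{STZ} J. Song, G. Tian and Z. Zhang, \emph{Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345.
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, arXiv:2505.14939.
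\bibitem[TY]{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).
\bibitem[T1]{T1} V. Tosatti, \emph{Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).
\bibitem[T2]{T2} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010).
\bibitem[Yan]{Yan} D. Yan, \emph{A gluing theorem for collapsing warped-QAC Calabi-Yau manifolds}, arXiv preprint, December 2024.
\end{thebibliography}

\end{document}
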